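\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Inv}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\,\mathrm{d}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A quantitative homotopy theorem]{A quantitative homotopy theorem for fractional Sobolev maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the least conformal energy in the homotopy class of a map between closed manifolds linearly by a weighted measure of its jumps. This gives the sharp estimate of the Hopf invariant for every fractional order $0<s<1$, answering a question of Van Schaftingen. It also shows that smooth maps need not be sequentially weakly dense in $W^{s,p}$ when $0<s<1$ and $sp\geq2$ is an integer.
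\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $m\geq 2$, and let $N$ be a closed (compact, boundaryless) submanifold of $\R^\nu$. The gap potential of a continuous map $f:M\to N$ at the level $\eps>0$ is
\[
 I_\eps(f):=\iint_{|f(x)-f(y)|>\eps}\frac{\dif x\dif y}{d(x,y)^{2m}}.
\]
For $0<s<1$ and $p=m/s$, the energy of $f$ in the critical Sobolev space $W^{s,p}$ is
\begin{equation}\label{layer}
 E_s(f):=\iint_{M\times M}\frac{|f(x)-f(y)|^p}{d(x,y)^{2m}}\dif x\dif y
 =p\int_0^\infty\eps^{p-1}I_\eps(f)\dif\eps .
\end{equation}
Its counterpart for $s=1$ is the conformal energy $E_1(f):=\int_M|Df|^m$. A basic problem is to determine how complicated the homotopy class of $f$ can be when one of these quantities is given.

For the degree of a map $\Sp^m\to\Sp^m$, Kronecker's formula gives $|\deg f|\leq CE_1(f)$. The same bound holds with $E_s$, by Bourgain, Brezis and Mironescu \cite{BBM}, and with $I_\eps$, by Bourgain, Brezis and Nguyen \cite{BBN}. Nguyen later found the optimal range of $\eps$ and the optimal dependence on $\eps$ \cite{Ng07,Ng17}.

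Less is known for invariants that homology does not detect. The first of these is the Hopf invariant $H(f)$ of a map $\Sp^{m}\to\Sp^{2n}$, where $m=4n-1$. It satisfies the sharp inequality
\begin{equation}\label{riviere}
 |H(f)|\leq C\,E_1(f)^{(m+1)/m}
\end{equation}
of Rivi\`ere \cite{Ri} (see also \cite{HR}). Using commutator estimates, Schikorra and Van Schaftingen \cite{SVS} replaced $E_1$ by $E_s$ for $s\geq 1-1/(4n)$. For smaller $s$, and for gap potentials, the decomposition theorem of \cite{VS} gives a finite bound, though not a polynomial one. Van Schaftingen \cite{VS} asked whether \eqref{riviere} remains true in these cases. To our knowledge, the question has remained open.

We answer it by a theorem that applies to all homotopy invariants at once. Set
\[
 \En(f):=\inf\{E_1(g): g:M\to N \text{ is Lipschitz and homotopic to } f\}.
\]
The admissible numbers $\eps_0$ below are defined in Section \ref{admissible}. Every sufficiently small number is admissible.

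\begin{theorem}\label{main}
Let $\eps_0$ be admissible for $N$. If $f:M\to N$ is continuous, then for $0<\eps\leq\eps_0$ we have
\begin{equation}\label{main estimate}
 \En(f)\leq C\,\eps^m I_\eps(f),
\end{equation}
where $C$ depends only on $M$, $N$ and $\eps_0$.

The estimate is sharp in every homotopy class: the infimum of $\eps^mI_\eps$ over the class of $f$ is at most $C'\En(f)$, with $C'$ depending only on $M$.
\end{theorem}

It follows that the least values of the energies $E_s$, $0<s\leq1$, in a homotopy class are all comparable (Section \ref{fractional}), and that \eqref{riviere} holds with $\eps^mI_\eps$ or with any $E_s$ in place of $E_1$ (Section \ref{hopf}). In Section \ref{weak} we deduce that weak approximation by smooth maps can fail in $W^{s,p}$ whenever $0<s<1$ and $sp\geq2$ is an integer. Such counterexamples were known for $s\geq1$ \cite{Be,DVS}.

Our starting point is the idea behind the quantitative Balian-Low theorem of Nitzan and Olsen \cite{NO}. They sample a function on a grid and show that a topological obstruction forces a jump between neighboring samples. Moving the grid turns this into a lower bound for the measure of the set of jumps, which they exploit by comparing the function with a smoothed copy. We sample at all dyadic scales simultaneously, and show that the \emph{number} of jumps controls the homotopy class. Counting the positions and scales at which a smoothed map leaves its target is also the basis of \cite{BBM,BBN,VS}. The new step is to build, from $J$ jumps, a representative whose energy is linear in $J$.

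Section \ref{prelim} contains the background and the sampling lemma. Theorem \ref{main} is proved in Section \ref{proof} and applied in Section \ref{related}. We close with a question.

\section{Preliminaries}\label{prelim}

Here we define admissible numbers, recall why long necks cost no energy, and count the jumps of a map on a family of grids.

Both sides of \eqref{main estimate} are unchanged when the metric is rescaled, so we assume $\diam M=1$. The open ball $B(x,r)$ then has volume comparable to $r^m$ for $r\leq1$. We write $|Dg|$ for the operator norm. The letters $C,c$ denote positive constants whose values may vary.

\subsection{Admissible numbers}\label{admissible}

\begin{definition}
Let $U$ be the union of the convex hulls of all subsets of $N$ of diameter at most $\eps_0$. The number $\eps_0>0$ is \emph{admissible} if there is a Lipschitz map $\Pi:U\to N$ that equals the identity on $N$.
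\end{definition}

The nearest point projection shows that small numbers are admissible. For $N=\Sp^k$, every
\begin{equation}\label{range}
 \eps_0<\sqrt{2+2/(k+1)}
\end{equation}
is admissible. Indeed, by Carath\'eodory's theorem, each $y\in U$ is a convex combination $\sum\lambda_iy_i$ of $k+2$ unit vectors with $|y_i-y_j|\leq\eps_0$. Hence
\[
 |y|^2=1-\frac12\sum_{i,j}\lambda_i\lambda_j|y_i-y_j|^2\geq1-\frac{\eps_0^2}{2}\cdot\frac{k+1}{k+2}>0,
\]
and we may take $\Pi(y)=y/|y|$. The threshold in \eqref{range} is the one shown in \cite{Ng07} to be optimal for the degree.

\subsection{Necks}

The next lemma is a familiar consequence of conformal invariance (compare \cite{VS}). It uses the assumption $m\geq2$.

\begin{lemma}\label{neck}
There are $r_*,C_0>0$, depending only on $M$, with the following property. Let $0<r<R\leq r_*$, and let $g:M\to N$ be a Lipschitz map that depends only on $d(x,a)$ when $r<d(x,a)<R$. Then, for every $\eta>0$, there is a Lipschitz map $\tilde g$, homotopic to $g$ and equal to $g$ outside $B(a,R)$, such that
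\[
 \int_{B(a,R)}|D\tilde g|^m\leq(1+C_0r)\int_{B(a,r)}|Dg|^m+\eta .
\]
\end{lemma}

\begin{proof}
Let $r_*$ be half the injectivity radius, and use normal coordinates at $a$. For $0<\lambda<1$, put $\kappa=\log(R/r)/\log(R/(\lambda r))$. Let $h$ be the identity outside $B(a,R)$, and set
\[
 h(x)=\frac x\lambda\quad\text{if } |x|\leq\lambda r,\qquad
 h(x)=R\Big(\frac{|x|}R\Big)^{\kappa}\frac{x}{|x|}\quad\text{if }\lambda r\leq|x|\leq R.
\]
Then $h$ is Lipschitz and homotopic to the identity. Take $\tilde g=g\circ h$.

On $B(a,r)$ the metric is Euclidean up to a factor $1+O(r)$, and dilations preserve the Euclidean energy. So the energy of $\tilde g$ on $B(a,\lambda r)$ is at most $1+C_0r$ times that of $g$ on $B(a,r)$. On the remaining annulus $\tilde g$ is radial, whence $|D\tilde g|\leq \kappa R\operatorname{Lip}(g)/|x|$. Its energy there is $O(\kappa^m\log(R/(\lambda r)))$, which tends to $0$ with $\lambda$.
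\end{proof}

\subsection{Jumps on grids}

For each $k\geq0$, fix a maximal set $X_k\subset M$ whose points are more than $2^{-k}$ apart. Thus $X_0$ is a single point, and every point of $M$ is within $2^{-k}$ of $X_k$. A \emph{vertex} is a pair $v=(x_v,r_v)$ with $r_v=2^{-k}$ and $x_v\in X_k$. Two distinct vertices are \emph{neighbors} if
\[
 \max\{r_v,r_w,d(x_v,x_w)\}\leq128\min\{r_v,r_w\}.
\]
Suppose that a sample point $p_v\in B_v:=B(x_v,r_v)$ is given for each vertex. We say that $v$ is \emph{marked} if $|f(p_v)-f(p_w)|>\eps$ for some neighbor $w$.

The following lemma is our version of the averaging step in \cite[Lemma 2]{NO}.

\begin{lemma}\label{jumps}
The sample points can be chosen so that the number $J$ of marked vertices satisfies $J\leq CI_\eps(f)$, with $C$ depending only on $M$.
\end{lemma}

\begin{proof}
Choose the points $p_v$ independently and uniformly in $B_v$. The expected value of $J$ is at most
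\[
 \iint_{|f(x)-f(y)|>\eps}\ \sum_{v,w\text{ neighbors}}\frac{\mathbf 1_{B_v}(x)\mathbf 1_{B_w}(y)}{|B_v|\,|B_w|}\dif x\dif y .
\]
Fix $x\neq y$. For each $k$, the number of nonzero terms with $r_v=2^{-k}$ is bounded, and each of them is at most $C2^{2km}$. There are no such terms unless $d(x,y)\leq257\cdot2^{-k}$. The sum is therefore at most $Cd(x,y)^{-2m}$. Finally, for some choice of the points, $J$ does not exceed its expected value.
\end{proof}

Note that $I_\eps(f)$, and hence $J$, is finite because $f$ is uniformly continuous.

\section{Proof of Theorem \ref{main}}\label{proof}

We first use the samples to smooth $f$. We then find a variable smoothing scale that avoids the marked vertices, and locate the necks to which Lemma \ref{neck} will be applied.

\subsection{The smoothed map}

Fix sample points as in Lemma \ref{jumps}. For $x\in M$ and $0<t\leq1$, set
\[
 \psi_v(x,t)=\Big(2-\frac{d(x,x_v)}{r_v}\Big)_+\Big(1-\Big|\log_2\frac t{r_v}\Big|\Big)_+ .
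\]
Since $\sum_v\psi_v\geq1$, we may define $\phi_v=\psi_v/\sum_w\psi_w$ and
\[
 F(x,t)=\sum_v\phi_v(x,t)f(p_v),\qquad F(x,0)=f(x).
\]
The map $F:M\times[0,1]\to\R^\nu$ is continuous, and $F(\cdot,1)$ is constant. We call $v$ \emph{active} at $(x,t)$ if
\[
 d(x,x_v)\leq2r_v\qquad\text{and}\qquad t/2\leq r_v\leq2t .
\]

\begin{lemma}\label{smooth}
Let $\eps\leq\eps_0$ and $0<t\leq1$. If no vertex active at $(x,t)$ is marked, then $F(x,t)\in U$, and $F$ has Lipschitz constant at most $C\eps/t$ in a neighborhood of $(x,t)$.
\end{lemma}

\begin{proof}
In a small neighborhood of $(x,t)$, only the vertices active at $(x,t)$ contribute to $F$. Their number is bounded, and the corresponding $\phi_v$ have Lipschitz constants at most $C/t$ there. Any two of these vertices are neighbors, so the values $f(p_v)$ form a set of diameter at most $\eps$. This proves the first claim. For the second, fix an active vertex $w$ and write $F=f(p_w)+\sum_v\phi_v\,(f(p_v)-f(p_w))$.
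\end{proof}

\subsection{Finite sets and their necks}

Let $Z\subset M$ be a finite set, and let $\rho(x)$ be the distance from $x$ to the second nearest point of $Z$. The function $\rho$ is positive and $1$-Lipschitz. We assume that
\begin{equation}\label{dense}
 \rho\leq r_0:=\min\{r_*,1\}/8\qquad\text{on } M .
\end{equation}
For $Y\subsetneq Z$ with at least two points, put $r_Y=\diam Y$ and $R_Y=d(Y,Z\setminus Y)$. We call $Y$ \emph{isolated} if $R_Y\geq100\,r_Y$. For each isolated set we fix a point $a_Y\in Y$ and define
\begin{align*}
 A_Y&=\{x: 2r_Y<d(x,a_Y)<R_Y/4\},\\
 A_Y'&=\{x: 4r_Y<d(x,a_Y)<R_Y/8\},\qquad B_Y=B(a_Y,R_Y/8).
\end{align*}
The annuli $A_Y'$ are the necks. The complement of their union is denoted by $T$.

The next lemma is a thick--thin decomposition. Similar counts underlie the well-separated pair decomposition in computational geometry \cite{CK}.

\begin{lemma}\label{thick}
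The following statements hold.
\begin{itemize}
\item[(i)] Two isolated sets $Y,Y'$ are disjoint or nested. If they are disjoint, so are $B_Y$ and $B_{Y'}$. If $Y'\subsetneq Y$, then $r_{Y'}\leq r_Y/100$ and $B_{Y'}\subset B(a_Y,4r_Y)$.
\item[(ii)] The annuli $A_Y$ are pairwise disjoint, $R_Y\leq r_*$, and
\[
 \tfrac12d(x,a_Y)\leq\rho(x)\leq\tfrac32d(x,a_Y),\qquad x\in A_Y .
\]
\item[(iii)] $\int_T\rho^{-m}\leq C\,\#Z$, with $C$ depending only on $M$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Suppose that $Y$ and $Y'$ meet and that $r_{Y'}\leq r_Y$. Every point of $Y'$ is then within $r_Y<R_Y$ of $Y$, so $Y'\subset Y$. If the inclusion is strict, then $100\,r_{Y'}\leq R_{Y'}\leq r_Y$, which gives the last claim. If the sets are disjoint, then $d(a_Y,a_{Y'})\geq\max\{R_Y,R_{Y'}\}$, so the balls are disjoint.

(ii) Let $x\in A_Y$ and $r=d(x,a_Y)$. The distances from $x$ to the points of $Y$ lie in $(r/2,3r/2)$, while all other points of $Z$ are farther than $3r$. This gives the bounds for $\rho$. It also gives $Y=\{z\in Z: d(x,z)\leq3d(x,Z)\}$, so $x$ determines $Y$. Every value $r\in(2r_Y,R_Y/4)$ occurs on a shortest geodesic from $a_Y$ to $Z\setminus Y$. Hence \eqref{dense} yields $R_Y\leq8r_0\leq r_*$.

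(iii) Enumerate $Z$ as $z_1,z_2,\dots$ so that each $z_k$, $k\geq2$, is a point of $Z$ farthest from $\{z_1,\dots,z_{k-1}\}$. Denote its distance to this set by $\delta_k$.

Fix $x\in T$, write $\rho=\rho(x)$, and let $Y=\{z\in Z:d(x,z)\leq100\rho\}$. We claim that $\diam Y\geq\rho/100$. Otherwise $Y\neq Z$, since $\diam Z\geq1-2r_0$. Moreover, all points of $Y$ lie at distance between $0.99\rho$ and $1.01\rho$ from $x$, so $R_Y\geq98\rho$. Then $Y$ is isolated and $x\in A_Y'$, contrary to $x\in T$.

Thus there are $z,z'\in Y$ whose distance $\delta$ satisfies $\rho/100\leq\delta\leq200\rho$. Let $l$ be the least index such that every point of $Z$ is at distance less than $\delta/3$ from $\{z_1,\dots,z_l\}$. Choose $i,k\leq l$ with $d(z,z_i)<\delta/3$ and $d(z',z_k)<\delta/3$. These indices differ, and we may assume $i<k$. By the minimality of $l$,
\[
 \delta/3\leq\delta_k\leq d(z_i,z_k)\leq5\delta/3 .
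\]
It follows that $\rho(x)\geq\delta_k/400$ and $d(x,z_k)<200\rho\leq60000\,\delta_k$. As every $x\in T$ admits such an index $k$,
\[
 \int_T\rho^{-m}\leq\sum_{k\geq2}\Big(\frac{400}{\delta_k}\Big)^m\,|B(z_k,60000\,\delta_k)|\leq C\,\#Z. \qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
If $J=0$, then Lemma \ref{smooth} shows that $\Pi\circ F$ is a homotopy from $f$ to a constant. In this case $\En(f)=0$, so we assume $J\geq1$.

Fix a finite set $Z_0$, depending only on $M$, for which \eqref{dense} holds. For every marked vertex $v$, add to $Z_0$ two distinct points of $B_v$. The resulting set $Z$ satisfies \eqref{dense}, and
\begin{equation}\label{count}
 \#Z\leq\#Z_0+2J\leq CJ\leq CI_\eps(f).
\end{equation}

\emph{Step 1: Smoothing.} If a marked vertex $v$ is active at $(x,t)$, then $\rho(x)\leq3r_v\leq6t$. Therefore Lemma \ref{smooth} applies whenever $0<t\leq\rho(x)/8$. Set
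\[
 G(x)=F\big(x,\rho(x)/8\big).
\]
This map takes values in $U$, and near each $x$ its Lipschitz constant is at most $C\eps/\rho(x)$. The maps $x\mapsto\Pi(F(x,t\rho(x)/8))$, $0\leq t\leq1$, form a homotopy from $f$ to $\Pi\circ G$.

\emph{Step 2: Making the map radial on the necks.} For each isolated set $Y$, fix a shortest geodesic from $a_Y$ to $Z\setminus Y$. Given $x\in A_Y$, put $r=d(x,a_Y)$, and let $x^*$ be the point of this geodesic at distance $r$ from $a_Y$. The map $x\mapsto x^*$ is $1$-Lipschitz.

Consider the vertices that are active at $(x,\rho(x)/8)$ or at $(x^*,\rho(x^*)/8)$. By Lemma \ref{thick}(ii), they satisfy $r/32\leq r_v\leq3r/8$, and the points $x_v$ are at most $7r/2$ apart. So any two of them are neighbors, and by Step 1 none is marked. Consequently, the segment from $G(x)$ to $G(x^*)$ lies in $U$ and has length at most $\eps$.

Let $\theta_Y$ be the continuous piecewise linear function that equals $1$ on $[4r_Y,R_Y/8]$, vanishes outside $(2r_Y,R_Y/4)$, and is affine on the two remaining intervals. Then $|\theta_Y'(r)|\leq2/r$. Define
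\[
 G_1(x)=G(x)+\theta_Y\big(d(x,a_Y)\big)\,\big(G(x^*)-G(x)\big),\qquad x\in A_Y,
\]
and $G_1=G$ outside these disjoint annuli. The map $g=\Pi\circ G_1$ is Lipschitz, and moving along the segments shows that it is homotopic to $f$. On $A_Y'$ it depends only on $d(x,a_Y)$. By Step 1 and Lemma \ref{thick}(ii), we have $|Dg|\leq C\eps/\rho$ almost everywhere. Lemma \ref{thick}(iii) and \eqref{count} now give
\begin{equation}\label{thick energy}
 \int_T|Dg|^m\leq C\eps^mI_\eps(f).
\end{equation}

\emph{Step 3: Stretching the necks.} We apply Lemma \ref{neck}, with $r=4r_Y$ and $R=R_Y/8$, to the isolated sets one at a time, in order of increasing cardinality. The step for $Y$ changes the map only in $B_Y$. By Lemma \ref{thick}(i), it does not affect the necks that are still to be treated.

We claim that, right after the step for $Y$, the energy in $B_Y$ is at most
\[
 e^{8C_0r_Y}\int_{B_Y\cap T}|Dg|^m
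\]
plus an error that can be made arbitrarily small. Indeed, the ball $B(a_Y,4r_Y)$ consists of the disjoint balls $B_{Y'}$, for the maximal isolated sets $Y'\subsetneq Y$, and of a subset of $T$ on which the map is still $g$. Since $r_{Y'}\leq r_Y/100$ and
\[
 (1+4C_0r_Y)\,e^{8C_0r_Y/100}\leq e^{8C_0r_Y},
\]
the claim follows by induction.

There are finitely many steps, and the points outside all the balls $B_Y$ belong to $T$. We conclude that $\En(f)\leq e^{8C_0}\int_T|Dg|^m$. Together with \eqref{thick energy}, this proves \eqref{main estimate}.

\emph{Sharpness.} It is enough to show that every Lipschitz map $g$ satisfies
\begin{equation}\label{converse}
 \eps^mI_\eps(g)\leq C'E_1(g),\qquad\eps>0 .
\end{equation}
This inequality is known \cite{Ng06}, and we recall the reason. If $h$ is the Hardy--Littlewood maximal function of $|Dg|$, then $|g(x)-g(y)|\leq Cd(x,y)(h(x)+h(y))$. By symmetry,
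\[
 I_\eps(g)\leq2\int_M\int_{d(x,y)\geq c\eps/h(x)}\frac{\dif y}{d(x,y)^{2m}}\dif x\leq C\eps^{-m}\int_Mh^m .
\]
Since $m>1$, the maximal theorem gives \eqref{converse}.
\end{proof}

\section{Theorem \ref{main} and related results}\label{related}

We now apply Theorem \ref{main} to fractional energies, to the Hopf invariant, and to the weak approximation problem.

\subsection{Fractional Sobolev energies}\label{fractional}

\begin{proposition}\label{comparable}
Let $0<s<1$ and $p=m/s$. For every continuous $f:M\to N$,
\[
 c\,\eps_0^{p-m}\,\En(f)\leq(1-s)\inf_g E_s(g)\leq C(\diam N)^{p-m}\,\En(f).
\]
The infimum is taken over the maps homotopic to $f$, and $c,C$ do not depend on $s$ or $f$.
\end{proposition}

\begin{proof}
In \eqref{layer}, use \eqref{main estimate} for $0<\eps\leq\eps_0$ to get the lower bound. For the upper bound, use \eqref{converse} and note that $I_\eps$ vanishes for $\eps\geq\diam N$. In both cases, $p\int_0^b\eps^{p-m-1}\dif\eps=b^{p-m}/(1-s)$.
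\end{proof}

\begin{remark}
Any bound of a homotopy invariant by a power of $E_1$ therefore holds, with the same power, for $\eps^mI_\eps$ and for every $E_s$. This applies to the rational homotopy invariants studied by Hardt and Rivi\`ere \cite{HR}. For these, Park and Schikorra \cite{PS} obtained fractional estimates when $s$ is close to $1$.
\end{remark}

\subsection{The Hopf invariant}\label{hopf}

The next result answers the question from the introduction.

\begin{theorem}\label{hopf theorem}
Let $m=4n-1$ and $0<\eps_0<\sqrt{2+2/(2n+1)}$. Every continuous map $f:\Sp^m\to\Sp^{2n}$ satisfies
\begin{align*}
 |H(f)|&\leq C(n,\eps_0)\,\big(\eps^mI_\eps(f)\big)^{(m+1)/m}, && 0<\eps\leq\eps_0,\\
 |H(f)|&\leq C(n,s)\,E_s(f)^{(m+1)/m}, && 0<s<1 .
\end{align*}
In neither inequality can the exponent be lowered.
\end{theorem}

\begin{proof}
For completeness, we recall the proof of \eqref{riviere}. Let $\omega$ be the normalized volume form of $\Sp^{2n}$, and let $g$ be smooth. By Hodge theory and the Sobolev inequality, there is a form $\alpha$ with $\mathrm d\alpha=g^*\omega$ and $\|\alpha\|_{m/(2n-1)}\leq C\|g^*\omega\|_{m/(2n)}$. Whitehead's formula and H\"older's inequality give
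\[
 |H(g)|=\Big|\int\alpha\wedge g^*\omega\Big|\leq C\|g^*\omega\|_{m/(2n)}^2\leq CE_1(g)^{(m+1)/m}.
\]
This extends to Lipschitz maps by approximation. As $H$ is a homotopy invariant, we get
\begin{equation}\label{hopf class}
 |H(f)|\leq C\En(f)^{(m+1)/m}.
\end{equation}
Both inequalities now follow from Theorem \ref{main}, Proposition \ref{comparable} and \eqref{range}.

For sharpness, take a smooth map with nonzero Hopf invariant. Compose it with an $L$-Lipschitz self-map of $\Sp^{2n}$ of degree at least $cL^{2n}$, where $L$ is large. The composition $g$ has $|H(g)|\geq cL^{m+1}$ and $E_1(g)\leq CL^m$. By \eqref{converse} and \eqref{layer}, both $\eps^mI_\eps(g)$ and $E_s(g)$ are $O(L^m)$.
\end{proof}

\subsection{The weak approximation problem}\label{weak}

Let $sp=m$. For a map $u$ on an open set $\Omega\subset\R^{m+1}$, write
\[
 E_s(u;\Omega)=\iint_{\Omega\times\Omega}\frac{|u(x)-u(y)|^p}{|x-y|^{2m+1}}\dif x\dif y .
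\]
The weak approximation problem asks whether every $u\in W^{s,p}(\Omega,N)$ is the almost everywhere limit of smooth $N$-valued maps of bounded energy. Bethuel \cite{Be} showed that this fails in $W^{1,3}$ for $N=\Sp^2$. Detaille and Van Schaftingen \cite{DVS} found counterexamples for $s\geq1$ and all integers $sp\geq2$. We treat the range $0<s<1$.

\begin{theorem}\label{weak theorem}
Let $m\geq2$ be an integer and $\Omega=(0,1)^{m+1}$. There exist a closed manifold $N$ and a map $u\in W^{1,m}(\Omega,N)$ with the following property. If continuous maps $u_j:\Omega\to N$ converge to $u$ almost everywhere, then
\[
 E_s(u_j;\Omega)\to\infty\qquad\text{for every } 0<s<1 .
\]
When $m=4n-1$, one can take $N=\Sp^{2n}$.
\end{theorem}

By the Gagliardo--Nirenberg inequality, $u$ belongs to $W^{s,m/s}$ for all $0<s<1$. So a single map is a counterexample in all these spaces.

We follow the scheme of \cite{Be,DVS}, in which a periodic array of singularities leads to a branched transport problem. The examples in the next lemma are adapted from these papers. The new ingredient is Proposition \ref{comparable}. Let $\Sigma$ be the set of centers of the unit cubes of the grid $\Z^{m+1}$.

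\begin{lemma}\label{targets}
There exist a closed manifold $N$, a homotopy invariant $\Inv:C(\Sp^m,N)\to\Z$, and a locally Lipschitz $\Z^{m+1}$-periodic map $V:\R^{m+1}\setminus\Sigma\to N$ such that:
\begin{itemize}
\item[(i)] $\Inv$ induces a homomorphism on $\pi_m(N)$, and $|\Inv(f)|\leq C\En(f)^{(m+1)/m}$;
\item[(ii)] $|DV(x)|\leq C/\dist(x,\Sigma)$, and $\Inv(V|_{\partial[0,1]^{m+1}})\neq0$.
\end{itemize}
When $m=4n-1$, one can take $N=\Sp^{2n}$.
\end{lemma}

\begin{proof}
Remove from $\R^{m+1}$ the open balls of radius $1/4$ centered on $\Sigma$, and divide by $\Z^{m+1}$. This gives a compact manifold $K$ with boundary. Let $N$ be its double. The inclusion $K\to N$ and the folding map $N\to K$ are Lipschitz. Define $V$ by retracting each punctured ball radially onto its boundary and then projecting to $K\subset N$.

Given $f:\Sp^m\to N$, fold it into $K$ and lift it to $\R^{m+1}$, which is possible since $m\geq2$. Let $w(y)$ be the winding number of the lift around $y$, and put $\Inv(f)=\sum_{y\in\Sigma}w(y)$. This finite sum does not depend on the lift. It is a homotopy invariant, it is additive on $\pi_m(N)$, and it equals $1$ for the map in (ii). The function $w$ is integer valued and constant on each removed ball. For Lipschitz $f$, the isoperimetric inequality with multiplicities therefore gives
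\[
 |\Inv(f)|\leq C\int_{\R^{m+1}}|w|^{(m+1)/m}\leq CE_1(f)^{(m+1)/m},
\]
and (i) follows.

For $m=4n-1$ and $N=\Sp^{2n}$, take $\Inv=H$ and use \eqref{hopf class}. Let $q:\R^{2n}\to\Sp^{2n}$ be a periodic Lipschitz map that has degree one on each unit cube and equals a fixed point $b$ on its boundary. If $(x',x'')$ lies on the boundary of a unit cube of $\R^{2n}\times\R^{2n}$, then one of $q(x'),q(x'')$ equals $b$. Let $V(x',x'')$ be the other one. This is the Whitehead square of the identity of $\Sp^{2n}$, whose Hopf invariant is $\pm2$. Extend $V$ to be constant on the rays from the center of each cube.
\end{proof}

\begin{lemma}\label{log}
Fix $0<s<1$. Let $\ell$ be a sufficiently large integer and $\Omega_\ell=(-2\ell,2\ell)^{m+1}$. If continuous maps $u_j:\Omega_\ell\to N$ converge to $V$ almost everywhere, then
\[
 \Lambda:=\liminf_{j\to\infty}E_s(u_j;\Omega_\ell)\geq c\,\ell^{m+1}\log\ell,
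\]
where $c>0$ depends neither on $\ell$ nor on the sequence.
\end{lemma}

\begin{proof}
Assume $\Lambda<\infty$. Divide $[0,\ell]^{m+1}$ into unit cubes. We denote their faces of dimension $m$ by $\sigma$, and those of dimension $m-1$ by $\tau$.

\emph{Step 1: Moving the grid.} The set $S_\sigma=\partial(\sigma\times[0,1])$ is a bi-Lipschitz copy of $\Sp^m$. For $\zeta=(x,t)\in S_\sigma$, write $\bar\zeta=x$. For $a\in P:=[-1/4,1/4]^{m+1}$ and a continuous map $u$, set
\begin{align*}
 e_\sigma(u,a)&=\iint_{S_\sigma\times S_\sigma}\frac{|u(a+\bar\zeta)-u(a+\bar\zeta')|^p}{|\zeta-\zeta'|^{2m}}\dif\zeta\dif\zeta',\\
 e_\tau(u,a)&=\iint_{\tau\times\tau}\frac{|u(a+x)-u(a+x')|^p}{|x-x'|^{2m-1}}\dif x\dif x' .
\end{align*}
Let $e(u,a)$ be the sum of all these quantities. We claim that
\begin{equation}\label{average}
 \int_Pe(u,a)\dif a\leq CE_s(u;\Omega_\ell).
\end{equation}
If $|y-y'|\leq r$, then comparison with the values of $u$ on $B(y,r)$ gives
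\[
 |u(y)-u(y')|^p\leq\frac{C}{r^{m+1}}\int_{|h|\leq2r}\big(|u(y+h)-u(y)|^p+|u(y'+h)-u(y')|^p\big)\dif h .
\]
Insert this in $e_\sigma$, with $r=|\zeta-\zeta'|$. The faces are integer translates of finitely many model faces, and the integer translates of $P$ are disjoint. So, after summing over $\sigma$ and integrating in $a$, the expression in parentheses contributes at most $C\mu(h)$, where
\[
 \mu(h)=\int_{(-1,\ell+1)^{m+1}}|u(y+h)-u(y)|^p\dif y .
\]
The remaining integral is
\[
 \iint_{|\zeta-\zeta'|\geq|h|/2}|\zeta-\zeta'|^{-3m-1}\dif\zeta\dif\zeta'\leq C|h|^{-2m-1}.
\]
For $e_\tau$, both the exponent and the dimension drop by one, and the result is the same. Only $|h|\leq2\sqrt{m+1}$ occurs, so integrating in $h$ proves \eqref{average}.

By Fatou's lemma and Fubini's theorem, we can fix $a\in P$ and pass to a subsequence so that $e(u_j,a)\leq C(\Lambda+1)$ and $u_j\to V$ almost everywhere on each $a+\tau$. All the shifted faces are at distance at least $1/4$ from $\Sigma$, so $V$ is uniformly Lipschitz on them. The quantity $e_\tau$ is the $W^{s,p}$ energy on $a+\tau$, and $sp>\dim\tau$. By Morrey's embedding, the convergence on $a+\tau$ is uniform. Fix $j$ such that $|u_j-V|\leq\eps_0$ on every $a+\tau$.

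\emph{Step 2: An integer flow.} Orient the faces $\sigma$, and define
\[
 W(x,t)=\Pi\big(t\,u_j(a+x)+(1-t)V(a+x)\big),\qquad (x,t)\in\bigcup_\sigma S_\sigma .
\]
This makes sense because $0<t<1$ only when $x$ lies in some $\tau$. Put $k_\sigma=\Inv(W|_{S_\sigma})$. Since $p>m$, the energy $E_s$ of $W|_{S_\sigma}$ is at most $C(1+e_\sigma(u_j,a))$. Lemma \ref{targets}(i) and Proposition \ref{comparable} therefore give
\begin{equation}\label{flow cost}
 \sum_\sigma|k_\sigma|^{m/(m+1)}\leq C(\Lambda+\ell^{m+1}).
\end{equation}

Let $Q$ be one of the unit cubes. The map $W$ is defined on the $m$-skeleton of $\partial Q\times[0,1]$, which is $(m-1)$-connected. By Hurewicz's theorem, $\Inv\circ W_*$ is additive on the $m$-cycles of this skeleton. Hence, with suitable orientation conventions,
\[
 \sum_{\sigma\subset\partial Q}\pm k_\sigma=\Inv(V|_{a+\partial Q})-\Inv(u_j|_{a+\partial Q}),
\]
where a face shared by two cubes enters their sums with opposite signs. The last term vanishes, because $u_j$ is continuous on $a+Q$. By Lemma \ref{targets}(ii), the other term on the right is a nonzero integer independent of $Q$.

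\emph{Step 3: A bound at every scale.} Let $r\leq\ell/2$ be a positive integer. Summing the last identity over a cube $Q'$ of side $r$ made of unit cubes, we get $\sum_{\sigma\subset\partial Q'}|k_\sigma|\geq r^{m+1}$. Thus
\[
 \sum_{\sigma\subset\partial Q'}\min\{|k_\sigma|,r^{m+1}\}\geq r^{m+1}.
\]
There are at least $(\ell/2)^{m+1}$ such cubes, and each face lies on the boundary of at most $2r^m$ of them. It follows that
\[
 \sum_\sigma\frac1r\min\{|k_\sigma|,r^{m+1}\}\geq c\,\ell^{m+1}.
\]
We sum this over the powers of two $r\leq\ell/2$. For every $k\geq0$, the corresponding sum of $r^{-1}\min\{k,r^{m+1}\}$ is at most $Ck^{m/(m+1)}$. So the left side of \eqref{flow cost} is at least $c\,\ell^{m+1}\log\ell$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weak theorem}]
Let $R=2\ell\sqrt{m+1}$, so that $\Omega_\ell\subset B(0,R)$. Define
\[
 V_\ell(x)=\begin{cases}
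 V(x), & |x|\leq R,\\
 V\big((2R-|x|)\,x/|x|\big), & R\leq|x|\leq2R,\\
 V(0), & |x|\geq2R .
 \end{cases}
\]
This map is locally Lipschitz off a finite set. The function $|DV|^m$ is periodic, locally integrable, and bounded near the origin. Using polar coordinates, we obtain
\[
 \int|DV_\ell|^m\leq\int_{B(0,R)}|DV(y)|^m\Big(1+\frac{(2R)^m}{|y|^m}\Big)\dif y\leq C\ell^{m+1}.
\]

Set $\ell_k=2^{4^k}$ and $\lambda_k=2^{-k}\ell_k^{-m-1}$. For all large $k$, place in $\Omega$ a copy of $V_{\ell_k}$ shrunk by the factor $\lambda_k$. These copies are constant outside balls with summable radii, and we choose the balls to be disjoint. Let $u$ equal the $k$th copy on the $k$th ball, and $V(0)$ elsewhere.

Shrinking by $\lambda$ multiplies both $\int|Du|^m$ and $E_s$ by $\lambda$. Hence $\int_\Omega|Du|^m\leq C\sum2^{-k}$, and $u\in W^{1,m}(\Omega,N)$. On the other hand, suppose that continuous maps $u_j$ converge to $u$ almost everywhere. For each $s$ and all large $k$, Lemma \ref{log} gives
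\[
 \liminf_{j\to\infty}E_s(u_j;\Omega)\geq c\,\lambda_k\ell_k^{m+1}\log\ell_k\geq c\,2^k .
\]
Letting $k\to\infty$ completes the proof.
\end{proof}

\section{Open problem}

The representative constructed in Section \ref{proof} has controlled energy, but its Lipschitz constant may be very large. Suppose that $M=\Sp^m$ and that $N$ is simply connected. Is every continuous map $f$ homotopic to a map $g$ with
\[
 \operatorname{Lip}(g)^m\leq C\eps^mI_\eps(f)\,?
\]
By Theorem \ref{main}, it is equivalent to ask for this bound with $\En(f)$ in place of $\eps^mI_\eps(f)$.

\begin{thebibliography}{99}

\bibitem{Be} F.~Bethuel, \emph{A counterexample to the weak density of smooth maps between manifolds in Sobolev spaces}, Invent. Math. \textbf{219} (2020), 507--651.

\bibitem{BBM} J.~Bourgain, H.~Brezis, and P.~Mironescu, \emph{Lifting, degree, and distributional Jacobian revisited}, Comm. Pure Appl. Math. \textbf{58} (2005), 529--551.

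\bibitem{BBN} J.~Bourgain, H.~Brezis, and H.-M.~Nguyen, \emph{A new estimate for the topological degree}, C. R. Math. Acad. Sci. Paris \textbf{340} (2005), 787--791.

\bibitem{CK} P.~B.~Callahan and S.~R.~Kosaraju, \emph{A decomposition of multidimensional point sets with applications to $k$-nearest-neighbors and $n$-body potential fields}, J. ACM \textbf{42} (1995), 67--90.

\bibitem{DVS} A.~Detaille and J.~Van Schaftingen, \emph{Analytical obstructions to the weak approximation of Sobolev mappings into manifolds}, preprint, 2024.

\bibitem{HR} R.~Hardt and T.~Rivi\`ere, \emph{Connecting rational homotopy type singularities}, Acta Math. \textbf{200} (2008), 15--83.

\bibitem{Ng06} H.-M.~Nguyen, \emph{Some new characterizations of Sobolev spaces}, J. Funct. Anal. \textbf{237} (2006), 689--720.

\bibitem{Ng07} H.-M.~Nguyen, \emph{Optimal constant in a new estimate for the degree}, J. Anal. Math. \textbf{101} (2007), 367--395.

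\bibitem{Ng17} H.-M.~Nguyen, \emph{A refined estimate for the topological degree}, C. R. Math. Acad. Sci. Paris \textbf{355} (2017), 1046--1049.

\bibitem{NO} S.~Nitzan and J.-F.~Olsen, \emph{A quantitative Balian-Low theorem}, J. Fourier Anal. Appl. \textbf{19} (2013), 1078--1092; arXiv:1205.0163.

\bibitem{PS} W.~Park and A.~Schikorra, \emph{Quantitative estimates for fractional Sobolev mappings in rational homotopy groups}, Nonlinear Anal. \textbf{235} (2023).

\bibitem{Ri} T.~Rivi\`ere, \emph{Minimizing fibrations and $p$-harmonic maps in homotopy classes from $S^3$ into $S^2$}, Comm. Anal. Geom. \textbf{6} (1998), 427--483.

\bibitem{SVS} A.~Schikorra and J.~Van Schaftingen, \emph{An estimate of the Hopf degree of fractional Sobolev mappings}, Proc. Amer. Math. Soc. \textbf{148} (2020), 2877--2891.

\bibitem{VS} J.~Van Schaftingen, \emph{Estimates by gap potentials of free homotopy decompositions of critical Sobolev maps}, Adv. Nonlinear Anal. \textbf{9} (2020), 1214--1250.

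\end{thebibliography}

\end{document}
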